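# On the density of special Lagrangian cones in complex Euclidean space

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

The singularities of special Lagrangian $n$-folds in Calabi–Yau manifolds are modelled on special Lagrangian cones of $\mathbb C^n$. The first invariant of such a cone is its density $\Theta$, which plays the role of the multiplicity of a complex singularity. Many cones are known, starting with those of R. Harvey and H.B. Lawson [13]; see the survey of D. Joyce [15]. In [7], I. Castro and F. Urbano combine two minimal Legendrian submanifolds with a Lagrangian surface to obtain examples of larger dimension. Since procedures of this kind can be iterated, one would like to know whether new singularities of a given density keep appearing as the dimension grows.

In this paper we prove that they do not. Theorem 1 says that every irreducible special Lagrangian cone of density $\Theta$ in $\mathbb C^n$ is congruent to a product
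$$\mathbb R^{n-m}\times T',\qquad T'\subset\mathbb C^m,\qquad m\le C\,\Theta^{C},$$
where $C$ is an absolute constant. No symmetry or regularity is assumed, so the result covers every component of every tangent cone of a special Lagrangian integral current. The classification of these cones below a given density, in all dimensions at once, is thus reduced to finitely many dimensions. One of the examples of [7] shows that the exponent must be at least $2$.

The model for this statement is the inequality $\deg\ge\operatorname{codim}+1$ for irreducible nondegenerate projective varieties [12, Corollary 18.12]. For minimal submanifolds, S.Y. Cheng, P. Li and S.T. Yau [8] and T.H. Colding and W.P. Minicozzi [9] bound the dimension of the linear span by $C_n\Theta$. M. Haskins [14] applied the heat kernel comparison of [8] to special Lagrangian cones. Recent volume gaps for minimal submanifolds of spheres can be found in [10], [17] and, for hypersurfaces, [16]. We know of no earlier lower bound for the density of special Lagrangian cones that tends to infinity with $n$. Such a bound has to use the calibration, because cones over Clifford hypersurfaces have density less than $2$. It also has to use irreducibility, because a pair of transverse planes has density $2$.

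The last point is the main difficulty. An irreducible cone might consist of a few almost flat sheets joined by arbitrarily small necks, and the proof has to detect them. We count the eigenvalues of the link that lie slightly above the eigenvalue of the coordinate functions. A heat kernel argument bounds their number from above. To bound it from below we multiply low eigenfunctions by coordinates, as in the universal eigenvalue inequalities (see [11]). All errors are then measured with a weight adapted to the necks, so that their size never enters.

Section 2 collects the analysis on the link. Theorem 1 is stated in section 3 and reduced there to the two counts, which are carried out in section 4. In Corollary 1 we deduce that a closed connected minimal Legendrian submanifold of $\mathbb S^{2n-1}$ is totally geodesic or has at least $c\,n^c$ times the volume of $\mathbb S^{n-1}$. Corollary 2 shows that conical singularities of smaller density are only crossings of smooth sheets.

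## 2 Special Lagrangian cones in $\mathbb C^n$

We write $(z,w)=\sum z_a\bar w_a$, $\langle\,,\rangle=\Re(\,,)$ and $\Omega=dz_1\wedge\dots\wedge dz_n$. The complex coordinates of a point $x$ are $z_a(x)$ and its $2n$ real coordinates are $x_\alpha$.

A *special Lagrangian cone* is a nonzero locally integral $n$-current $T$ without boundary, invariant under dilations and calibrated by $\Re\,\Omega$. Its *density* $\Theta\ge1$ is its mass in the unit ball divided by the volume of the unit $n$-ball. We call $T$ *irreducible* if it is not the sum of two such cones, and *full* if its support lies in no real hyperplane. Densities add, so every cone is a sum of at most $\Theta$ irreducible ones.

Suppose $n\ge4$ and put
$$d=n-1,\qquad R=\sqrt d .$$
The *link* $\Sigma$ is the slice of $T$ by the sphere of radius $R$. It is an integral $d$-cycle, and $\mu$ will be its mass measure, normalized to have total mass one. Integrals and norms $\|\cdot\|_p$ refer to $\mu$. At almost every $x$, an oriented orthonormal tangent basis $e_1,\dots,e_d$ gives a unitary basis $x/R,e_1,\dots,e_d$ of $\mathbb C^n$ on which $\Omega=1$.

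Let $\nabla$ be the tangential gradient and $D$ the Euclidean one. Stationarity reads $\int\operatorname{div}_\Sigma X=\int\langle X,x\rangle$. Hence $\nabla$, defined on smooth functions, is closable. Let $H^1$ be the domain of its closure and $\mathcal L\ge0$ the operator of the Dirichlet form $\int|\nabla f|^2$. For a smooth function $\varphi$,
$$-\mathcal L\varphi=\operatorname{tr}_{T\Sigma}D^2\varphi-\langle x,D\varphi\rangle . \tag{1}$$
In particular *linear functions are eigenfunctions with eigenvalue $1$*.

For $f\in H^1$ the chain rule holds with Lipschitz outer functions, and $\nabla f=0$ almost everywhere on the preimage of a Lebesgue null set [5, Chapter I]. If $\nabla f=0$, the restrictions of $\Sigma$ to $\{f>t\}$ and $\{f\le t\}$ are cycles. So *if $T$ is irreducible, the kernel of $\mathcal L$ consists of the constants*.

We need two known results, in forms whose constants do not depend on $n$.

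**Proposition A** ([3], [4]). *For $f\in H^1$ with $\|f\|_2=1$,*
$$\int f^2\log f^2\le3\int|\nabla f|^2+\log\Theta . \tag{2}$$
*If the components of a vector valued function $v$ have spectrum in $[0,4/3]$, then*
$$\|v\|_p\le\Theta^{1/2}p\,\|v\|_2,\qquad p\ge2 . \tag{3}$$

*Proof:* By Almgren's theorem [3], mass minimizing integral $n$-currents of compact support satisfy the isoperimetric inequality with the constant of $\mathbb R^n$. This applies to the restrictions of $T$ to superlevel sets of compactly supported Lipschitz functions. Symmetrization then transfers the sharp Euclidean logarithmic Sobolev inequality to $T$:
$$\int_Tw^2\log w^2+n+\tfrac n2\log2\pi\le2\int_T|\nabla w|^2\quad\text{if }\int_Tw^2=1 .$$
Extend $f$ homogeneously with degree zero and take $w^2=f^2\,\Theta^{-1}(2\pi)^{-n/2}e^{-|x|^2/2}$. The Gaussian mean of $|x|^{-2}$ is $1/(n-2)$, so we get (2) with the constant $2d/(d-1)\le3$.

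By Gross's theorem [4, §5.2], (2) implies $\|e^{-t\mathcal L}\|_{2\to p}\le\Theta^{1/2}$ for $p=1+e^{4t/3}$. This gives (3) for scalar functions. The vector case follows from Minkowski's inequality in $L^{p/2}$. ◇

**Proposition B** ([8]). *The spectrum of $\mathcal L$ is discrete and its eigenfunctions are bounded. Define $a(\lambda)\ge0$ by $a(a+d-1)=d\lambda$. For $0<q<1$, the operator $q^{a(\mathcal L)}$ has a kernel $P_q$ with $\int P_q(x,y)\,d\mu(y)=1$ and*
$$0\le P_q(x,y)\le\Theta\,(1-q^2)\left(1-2q\langle x,y\rangle/d+q^2\right)^{-n/2}. \tag{4}$$

*Proof:* We recall the argument, since $\Sigma$ may be singular. Let $k_t(\zeta)$, with $\zeta=\langle x,y\rangle/d$, be the heat kernel of the round $d$-sphere of radius $R$ for its probability measure. Then $\partial_tk=d^{-1}(1-\zeta^2)k''-\zeta k'$. Differentiating the Gegenbauer expansion shows that $k''$ is a positive multiple of a heat kernel of the $(d+4)$-sphere, so $k''\ge0$. On $\Sigma$ we have $|\nabla\zeta|^2\le(1-\zeta^2)/d$, and therefore $(\partial_t+\mathcal L)k\ge0$.

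For continuous $f\ge0$, the function $u_t=\Theta\int k_t\,f(y)\,d\mu(y)$ is thus a supersolution. It satisfies $\liminf_{t\to0}u_t\ge f$ wherever $\Sigma$ has an approximate tangent plane. Testing with $(e^{-t\mathcal L}f-u_t)_+$ gives $e^{-t\mathcal L}f\le u_t$. Hence $e^{-t\mathcal L}$ has a kernel bounded by $\Theta k_t$, which proves the first assertion.

Finally $a$ is a Bernstein function with $a(0)=0$, so $q^{a(\lambda)}$ is an average of the functions $e^{-t\lambda}$. The same average of the $k_t$ is the Poisson kernel. ◇

**Example 1** *Let $n=2j\ge4$. After a change of phase, the cone over*
$$\left\{\tfrac1{\sqrt2}(e^{it}u,\,e^{-it}v)\ :\ t\in\mathbb R,\ u,v\in\mathbb S^{j-1}\subset\mathbb R^j\right\}$$
*is a full irreducible special Lagrangian cone with $\Theta\le\sqrt{\pi n}$.*

*Proof:* It is the case $p=q=j-1$ of [7, Theorem 1], for the surface $(r,t)\mapsto r(e^{it},e^{-it})/\sqrt2$. The displayed set is full, connected and embedded, and has volume $\pi2^{1-j}\operatorname{Vol}(\mathbb S^{j-1})^2$. The duplication formula gives $\Theta=2\sqrt\pi\,\Gamma(\frac{j+1}2)/\Gamma(\frac j2)\le\sqrt{\pi n}$. ◇

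## 3 A splitting theorem for special Lagrangian cones

**Theorem 1** *There is an absolute constant $C$ with the following property. Let $T$ be an irreducible special Lagrangian cone of density $\Theta$ in $\mathbb C^n$. Then, up to an element of $SU(n)$,*
$$T=\mathbb R^{n-m}\times T'\subset\mathbb C^{n-m}\times\mathbb C^m,\qquad m\le C\,\Theta^C,$$
*where $T'$ is an irreducible special Lagrangian cone of density $\Theta$ in $\mathbb C^m$.*

**Remark 1** By Example 1, no bound smaller than $\Theta^2/\pi$ can hold in general. The proof is effective, but we do not determine the best exponent.

**Remark 2** Two transverse planes show that irreducibility is necessary. The theorem also fails for submanifolds that are not cones: the Lagrangian catenoid [13] is connected and full, and has density $2$ at infinity in every dimension.

*Proof:* Suppose that $\langle x,Je\rangle$ vanishes on the support of $T$ for a unit vector $e$, where $J$ is the complex structure. The tangent planes are Lagrangian, so they contain $e$. As $\partial T=0$, the current is invariant under translations along $e$. It is therefore congruent to $\mathbb R\times T'$, with $T'$ irreducible, special Lagrangian and of the same density. Repeating this, it is enough to prove $n\le C\Theta^C$ when $T$ is full.

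From now on $C$ denotes absolute constants, and
$$X\lesssim Y\quad\text{means}\quad X\le C\Theta^C\,Y .$$
We assume that $n$ is *large*, meaning $n\ge C_0\Theta^{C_0}$ for a sufficiently big absolute constant $C_0$, and look for a contradiction. Any inequality $n^c\lesssim1$ with a fixed $c>0$ is one.

Put $\lambda_0=n^{-1/10}$ and let $K$ be the number of eigenvalues of $\mathcal L$ in $[0,\lambda_0]$. For $q=1/n$, (4) gives $P_q\le6\Theta$, so
$$\sum_jq^{2a(\lambda_j)}=\iint P_q^2\le6\Theta .$$
Since $a(\lambda)\le2\lambda$, it follows that $K\le12\Theta$. Divide $[\lambda_0/2,\lambda_0]$ into $K+1$ equal intervals. One of them, say $(\delta-\gamma,\delta+\gamma)$, contains no eigenvalue, and
$$\lambda_0/2\le\delta\le\lambda_0,\qquad\gamma^{-1}\lesssim n^{1/10}.$$

Let $F$, $E$ and $E_+$ be the real spans of the eigenfunctions with eigenvalues in $(0,\delta)$, $[1,1+\delta]$ and $(1,1+\delta]$ respectively. Put $k=\dim F\le K$. In Lemmas 2 and 6 we will prove, for irreducible $T$ and large $n$, that
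$$\dim E\le(k+1)n+\frac n2,\qquad\dim E_+>kn-\frac n2 .$$
So the eigenvalue $1$ has multiplicity less than $2n$. If $T$ is full, however, the $2n$ real coordinates are independent eigenfunctions with that eigenvalue. This contradiction proves the theorem. ◇

## 4 The spectrum of the link

In 4.1–4.3, $T$ is irreducible, $n$ is large, and the notation is that of section 3.

### 4.1 An upper bound

In this subsection functions are complex valued, and the product of gradients is extended bilinearly. Let $F_0=F\oplus\mathbb R1$. By irreducibility it contains all eigenfunctions with eigenvalue less than $\delta+\gamma$. Define
$$U=\Big\{u\in E\otimes\mathbb C\ :\ \int fz_a\bar u=0\ \text{ for all }f\in F_0,\ 1\le a\le n\Big\}.$$

**Lemma 1** *If $v=(v_1,\dots,v_n)$ with all $\bar v_a\in U$, then for $p\ge2$*
$$\Big\|\sum_az_av_a\Big\|_p\lesssim p^2n^{2/5}\|v\|_2 .$$

*Proof:* For any $v\in(E\otimes\mathbb C)^n$ put $G_v=\sum z_av_a$ and $B_v=\sum v_a\nabla z_a$. Then $|G_v|\le R|v|$ and $|B_v|\le|v|$. The operator $M=\mathcal L-1$ has norm at most $\delta$ on $E$. Test the equation of $v_a$ with $z_a\varphi$, test that of $z_a$ with $v_a\varphi$, and subtract. This gives
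$$\int\nabla G_v\cdot\nabla\varphi=\int G_{Mv}\,\varphi+2\int B_v\cdot\nabla\varphi,\qquad\varphi\in H^1. \tag{5}$$

Let $G_v^\sharp$ be the component of $G_v$ orthogonal to $F_0$. Choose $v$ with $\|v\|_2=1$ that maximizes $\|G^\sharp_v\|_2$. Taking for $\varphi$ the conjugate of $G_v^\sharp$, we obtain
$$\|\nabla G_v^\sharp\|_2^2\le\delta\|G_v^\sharp\|_2^2+2\|\nabla G_v^\sharp\|_2 .$$
Also $(\delta+\gamma)\|G_v^\sharp\|_2^2\le\|\nabla G_v^\sharp\|_2^2$, so the maximum is at most $2/\gamma$. For $v$ as in the statement, $G_v=G_v^\sharp$, and hence $\|G_v\|_2\le2\|v\|_2/\gamma$.

For higher moments we follow the method of [1]. Let $f$ be the real or imaginary part of $G_v$, put $H=\Theta^{1/2}p\|v\|_2$, and let $2\le s\le p$. Using $\varphi=|f|^{s-2}f$ in (5), together with Hölder's inequality and (3), we get
$$\int|f|^{s-2}|\nabla f|^2\le4H^2\|f\|_s^{s-2}+2\delta RH\|f\|_s^{s-1}.$$
Then (2), applied to $|f|^{s/2}$, gives
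$$\frac d{ds}\log\left(\Theta^{1/s}\|f\|_s\right)\le\frac{3H^2}{\|f\|_s^2}+\frac{2\delta RH}{\|f\|_s}.$$
So the derivative of $\Theta^{1/s}\|f\|_s$ is at most $\Theta^{1/2}(3+2\delta R)H$ wherever $\|f\|_s\ge H$. Since $\delta R\le n^{2/5}$, integration in $s$ finishes the proof. ◇

**Lemma 2** $\dim E\le(k+1)n+n/2$.

*Proof:* Otherwise $U$ contains orthonormal functions $u_1,\dots,u_N$ with $N>n/2$. On $\Sigma\times\Sigma$ define
$$\kappa(x,y)=N^{-1/2}\sum_ju_j(x)\overline{u_j(y)},\qquad\zeta=\xi+i\eta=(x,y)/R,\qquad W_t=e^{t\xi-t^2/2}.$$
Thus $\iint|\kappa|^2=1$. We will estimate
$$m(t)=\iint|\kappa|^2W_t$$
from above and from below at $t_0=n^{1/100}$.

Derivatives are taken in $x$. We have $\mathcal L\xi=\xi$, and $|\nabla\xi|^2+|\nabla\eta|^2\le1$ because the tangent basis is unitary. Hence $\frac d{dt}\int e^{t\xi}=t\int|\nabla\xi|^2e^{t\xi}$, which gives $\int e^{t\xi}\le e^{t^2/2}$. So in either variable, with the other one fixed,
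$$\|W_t\|_r\le e^{(r-1)t^2/2},\qquad\mu\{|\xi|>n^{1/4}\}\le2e^{-\sqrt n/2}. \tag{6}$$
By (3), (6) and Hölder's inequality, $m(1)\lesssim1$.

For fixed $x$, the function $y\mapsto\nabla\bar\zeta\cdot\nabla\kappa$ equals $\sum z_a(y)v_a(y)$, where
$$v_a=\frac1{R\sqrt N}\sum_j(\nabla\bar z_a\cdot\nabla u_j)(x)\,\bar u_j,\qquad\|v\|_2^2=\frac1{dN}\sum_j|\nabla u_j(x)|^2 .$$
The mean over $x$ of the last expression is at most $2/d$. Apply Hölder's inequality with exponents $p,p,p/(p-2)$, where $p=t_0^2+2$. By Lemma 1, (3) and (6), for $1\le t\le t_0$,
$$\iint|\kappa|\Big(|\nabla\bar\zeta\cdot\nabla\kappa|+|(\mathcal L-1)\kappa|\Big)W_t\le\varepsilon,\qquad\text{where }\varepsilon\lesssim p^3n^{-1/10}\lesssim n^{-1/25}. \tag{7}$$

Put
$$b=\iint|\nabla\eta|^2|\kappa|^2W_t,\qquad c=\Re\iint\bar\kappa\,\nabla\xi\cdot\nabla\kappa\,W_t,\qquad e=\iint|\nabla\kappa|^2W_t .$$
Testing $\mathcal L\xi=\xi$ with $|\kappa|^2W_t$ gives $m'\le2c-tb$. Testing $\mathcal L\kappa$ with $\bar\kappa W_t$ gives $e+tc\le m+\varepsilon$. Since $\nabla\xi=\nabla\bar\zeta+i\nabla\eta$, we also have $|c|\le\sqrt{be}+\varepsilon$. Consequently
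$$tm'\le e+2t\varepsilon\qquad\text{and}\qquad tm'\le2tc .$$
Twice the first inequality plus the second yields $tm'\le m+2t\varepsilon$. Integrating $(m/t)'\le2\varepsilon/t$, we arrive at
$$m(t_0)\lesssim t_0 . \tag{8}$$

Now take $q=t_0/R$. As $a(\lambda)\le\lambda$ for $\lambda\ge1$, and $q^\delta\ge1/2$,
$$\iint\bar\kappa\,P_q\ge\sqrt N\,q^{1+\delta}\ge t_0/3,\qquad\text{and so}\qquad\iint|\kappa|^2P_q\ge t_0^2/9 .$$
Let $s=(2t_0\xi-t_0^2)/d$, so that $|s|\le3t_0/R$. By (4),
$$P_q\le\Theta(1-s)^{-n/2}\le\Theta\,W_{t_0}\,e^{(s+ns^2)/2}.$$
The last factor is at most $C$ where $|\xi|\le n^{1/4}$, and at most $e^{10t_0^2}$ everywhere. By (3) and (6), the set $\{|\xi|>n^{1/4}\}$ contributes at most $C\Theta^2e^{11t_0^2-\sqrt n/6}\lesssim1$ to $\iint|\kappa|^2P_q$. Therefore $t_0^2\lesssim m(t_0)+1$, which contradicts (8). ◇

### 4.2 A class of weights

From now on functions are real. We suppose $k\ge1$ and put
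$$L=10^{-6}k^{-4}n,\qquad L_1=\frac n{320k^3},$$
so that $n\lesssim L$. A smooth positive function $h$ on $\mathbb R^{2n}\setminus\{0\}$, homogeneous of degree two, will be called *admissible* if
$$\operatorname{tr}_\Pi D^2h\ge L\left(1+|Dh|^2/h\right) \tag{9}$$
for every real subspace $\Pi$ with $d-2\le\dim\Pi\le d$. For example, $|x|^2$ is admissible. One should think of $\sqrt h$ as the distance to a set of large codimension that contains the necks.

In terms of $u=1/h$, condition (9) reads
$$-\operatorname{tr}_\Pi D^2u\ge Lu^2+\left(L|Du|^2-2|D_\Pi u|^2\right)/u,$$
and the right side is convex in $(u,Du)$. So *weighted harmonic means of admissible functions are admissible*. For admissible $h$ we write
$$N_h(u)^2=\int h|\nabla u|^2 .$$
The first assertion below is a Hardy inequality of a kind familiar on minimal submanifolds (compare [6]).

**Lemma 3** *Let $h$ be admissible. Then:*

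1. *$\int u^2/h\le CL^{-1}\|u\|_{H^1}^2$ for all $u\in H^1$.*
2. *$\|\mathcal Lf\|_2^2\le CL^{-1}N_h(f)^2$ for all $f\in F$.*
3. *If $u_0,\dots,u_K\in H^1$ and $u_iu_j=0$ for $i\neq j$, then $\|u_i\|_2^2\le C(L\lambda_0)^{-1}N_h(u_i)^2$ for some $i$.*

*Proof:* Put $w=1+|Dh|^2/h$. By (1) and (9), $-\mathcal Lh\ge Lw-2h$. Let $\vartheta=L/(L+h)$ and $\chi=1-\vartheta$. Testing with $u^2/h$ and with $\vartheta u^2$, and applying the Cauchy–Schwarz inequality, we obtain
$$(L-2)\int\frac{wu^2}h\le\int|\nabla u|^2+2\int u^2, \tag{10}$$
$$(L-2)\int w\vartheta u^2\le N_h(u)^2+2L\int\chi u^2. \tag{11}$$
The first inequality proves 1. We also note that $\chi^2\le h/L$ and $|\nabla\chi|^2\le w\vartheta/L$.

For 2., let $\varphi=\mathcal Lf\in F$, so that $\|\nabla\varphi\|_2\le\|\varphi\|_2$. Since $1/\chi=1+L/h$, (10) gives
$$\int\varphi^2/\chi\le C\|\varphi\|_2^2,\qquad\int|\nabla(\chi\varphi)|^2/h\le C\|\varphi\|_2^2/L .$$
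Using the Cauchy–Schwarz inequality twice,
$$C^{-1}\|\varphi\|_2^2\le\int\chi\varphi^2=\int\nabla f\cdot\nabla(\chi\varphi)\le CL^{-1/2}N_h(f)\|\varphi\|_2 .$$

For 3., suppose that $N_h(u)^2<cL\lambda_0\|u\|_2^2$ for a small absolute constant $c$. Then (11) and $w\ge1$ give $\int\chi u^2\ge\|u\|_2^2/6$ and $\int w\vartheta u^2\le3\|u\|_2^2$. Hence
$$\|\chi u\|_2\ge\|u\|_2/6,\qquad\|\nabla(\chi u)\|_2^2\le(2c\lambda_0+6/L)\|u\|_2^2 .$$
So $\chi u$ has Rayleigh quotient at most $\lambda_0$. By the min-max principle this cannot happen for all the $K+1$ functions $u_i$. ◇

The next lemma uses the calibration to control the flux of rotations through the necks. We write $u\wedge v=u\otimes v-v\otimes u$, and $\|\cdot\|_*$ denotes the trace norm of a matrix.

**Lemma 4** *Let $h$ be admissible. There is an $\mathbb R^{2n}$-valued two-form $\sigma$ on $\Sigma$, with $|\sigma(X,Y)|\le\sqrt h\,|X||Y|/L$, such that for all bounded $f,g\in H^1$*
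$$\int g\,x\wedge\nabla f=\int x\wedge\sigma(\nabla g,\nabla f)+\Psi(g,f),\qquad\|\Psi(g,f)\|_*\lesssim n^{-9/20}N_h(f)N_h(g).$$

*Proof:* For $v\in\mathbb R^{2n}$ consider the $(d-1)$-form $\omega_v=\Re\,\Omega(x/R,v,\cdot)$. In the ball of radius $R$ its comass is at most $|v|$, and that of $d\omega_v$ is at most $R|v|$. Expanding $v$ in the unitary basis $x/R,e_1,\dots,e_d$ shows that, on $\Sigma$,
$$df\wedge\omega_v=\langle v,\nabla f\rangle\operatorname{vol}.$$

Let $\phi_t$ be the flow of $-Dh$. It is defined for all $t$, and it decreases both $h$ and $|x|$. Its Jacobian $j(t)$ on a plane of dimension $d-2$ or $d-1$ satisfies $j'=-\tau j$, where $\tau$ is the trace of $D^2h$ on the image plane. By (9), $\tau\ge L$ and $\tau\ge L|Dh|/\sqrt h$. Thus, along the trajectory of $x$,
$$j(t)\le e^{-Lt},\qquad\int_0^\infty j\,|Dh|\,dt\le\sqrt{h(x)}/L .$$
Put $H_t\alpha=\int_0^t\phi_s^*(\iota_{Dh}\alpha)\,ds$. Cartan's formula gives $\omega_v=d\sigma_v+\rho_v$, where
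$$\sigma_v=H_t\omega_v,\qquad\rho_v=H_td\omega_v+\phi_t^*\omega_v .$$
For $t$ large enough, the comasses of $\sigma_v$ and $\rho_v$ at points of $\Sigma$ are at most $|v|\sqrt h/L$ and $2R|v|\sqrt h/L$.

Since $\partial\Sigma=0$, the forms $g\,df\wedge d\sigma_v$ and $dg\wedge df\wedge\sigma_v$ have the same integral. Everything is linear in $v$, so
$$\int g\nabla f=\int\sigma(\nabla g,\nabla f)+\int g\,\rho(\nabla f),$$
with $\sigma$ as in the statement and $|\rho(X)|\le2R\sqrt h\,|X|/L$. Replacing $g$ by $gx_\alpha$ gives the required formula with
$$\Psi(g,f)=\int g\,\Xi(\nabla f),\qquad\Xi(X)=\sum_\nu e_\nu\wedge\sigma(e_\nu,X)+x\wedge\rho(X).$$
Here $\|\Xi(X)\|_*\le6d\sqrt h\,|X|/L\lesssim\sqrt h\,|X|$. Stationarity gives $\int x\wedge\nabla(fg)=0$, so $\Psi$ is skew-symmetric in $f$ and $g$.

It remains to estimate $\Psi$. The image under $f$ of the measure $\sqrt h\,|\nabla f|\,\mu$ is absolutely continuous; call its density $\varrho$. For $j\in\mathbb Z$ let $I_j=\{2^j<\varrho\le2^{j+1}\}$, let $\ell_j$ be its Lebesgue measure, and put $f_j=\int_{-\infty}^f1_{I_j}$. Then
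$$0\le f_j\le\ell_j,\qquad\int\sqrt h\,|\nabla f_j|\le2^{j+1}\ell_j,\qquad\sum_j\nabla f_j=\nabla f,\qquad\sum_jN_h(f_j)^2=N_h(f)^2 .$$
Define $g_i$ and $\ell_i'$ from $g$ in the same way. By skew-symmetry $\Psi(g,f)=\sum_{i,j}\Psi(g_i,f_j)$, and in each term the derivative can be put on either factor. So $\|\Psi(g_i,f_j)\|_*\lesssim2^{\min(i,j)}\ell_i'\ell_j$. As $2^{\min(i,j)}=2^{-|i-j|/2}\,2^{i/2}\,2^{j/2}$, we get
$$\|\Psi(g,f)\|_*\lesssim\Big(\sum_i2^i\ell_i'^2\Big)^{1/2}\Big(\sum_j2^j\ell_j^2\Big)^{1/2}.$$

Divide $[0,\ell_j]$ into $K+1$ equal intervals, and let $u_i$ be the distance from $f_j$ to the complement of the $i$-th one. For the index $i$ given by Lemma 3.3,
$$\frac{2^j\ell_j^2}{4(K+1)^2}\le\int u_i\sqrt h\,|\nabla u_i|\le\|u_i\|_2\,N_h(u_i)\le C(L\lambda_0)^{-1/2}N_h(f_j)^2 .$$
Summing over $j$ gives $\sum2^j\ell_j^2\lesssim n^{-9/20}N_h(f)^2$. The same holds for $g$, and the lemma follows. ◇

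Finally we need a supply of admissible functions.

**Lemma 5** *Let $S$ be a closed ball in an affine hyperplane of $\mathbb R^k$ (a point if $k=1$). Let $q_s$, $s\in S$, be positive definite quadratic forms on $\mathbb R^{2n}$ such that $q_s(x)$ is smooth and convex in $s$. Suppose that $q_s(x)\le17k|x|^2$, and that $\operatorname{tr}_\Pi q_s\ge L_1$ for every $(d-2)$-plane $\Pi$. Then there is an admissible $h$ with $h\le2\min_sq_s$.*

*Proof:* Fix $x\ne0$ and let $m=q_{s_*}(x)$ be the minimum over $S$. Put $I_p=\int_Sq_s^{-p}ds$, and let $\mathbb E_p$ be the mean for the probability measure $q_s^{-p}ds/I_p$.

The field $(s-s_*)q_s^{-p}$ has nonnegative flux through $\partial S$, and $(s-s_*)\cdot\partial_sq\ge q-m$ by convexity. The divergence theorem gives $k-1\ge p\,\mathbb E_p(1-m/q)$. Therefore
$$\mathbb E_p(1/q)\ge\frac1{2m}\qquad\text{whenever }p\ge2k. \tag{12}$$
Take $p=2k$ and $r=\sqrt n\ge p$, and define
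$$h=(I_p/I_{p+r})^{1/r}=(\mathbb E_p\,q^{-r})^{-1/r}.$$
This function is smooth and homogeneous of degree two. By Jensen's inequality and (12), $m\le h\le2m$.

Let $\Pi$ be as in (9) and put $\Gamma=68k$. Then $|D\log q|^2\le\Gamma/m$ and $2L_1\le\operatorname{tr}_\Pi D^2q\le\Gamma n$. For every exponent $P$ we have $D\log I_P=-P\,\mathbb E_P(D\log q)$ and
$$D^2\log I_P=-P\,\mathbb E_P\frac{D^2q}q+P\,\mathbb E_P(D\log q\otimes D\log q)+P^2\operatorname{Cov}_P(D\log q).$$
We use these formulas with $P=p$ and $P=p+r\le2r$, together with (12). They give $|D\log h|^2\le9\Gamma/m$ and
$$m\operatorname{tr}_\Pi D^2\log h\ge L_1-(6r+pn/r)\Gamma\ge L_1/2,$$
where the last step holds because $n$ is large. So $\operatorname{tr}_\Pi D^2h\ge L_1/2$ and $|Dh|^2/h\le18\Gamma$. Since $L(1+18\Gamma)\le L_1/2$, condition (9) holds. ◇

### 4.3 A lower bound

**Lemma 6** $\dim E_+>kn-n/2$.

*Proof:* This is clear if $k=0$. Suppose that $k\ge1$ and $\dim E_+\le kn-n/2$.

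Consider the determinant of the quadratic form $N_h^2$ in a fixed basis of $F$. By Lemma 3.2, its infimum over all admissible $h$ is positive. We fix an admissible $h$ for which it is at most twice the infimum. Let $f_1,\dots,f_k$ be an $N_h$-orthonormal basis of $F$.

To $b=(b_1,\dots,b_k)\in\mathbb R^k\otimes\mathbb R^{2n}$ we associate the function and the vector field
$$y_b=\sum_i\langle b_i,x\rangle f_i,\qquad A_b=\sum_i\langle b_i,x\rangle\nabla f_i .$$
The subspace $Z=\{b:y_b\perp E_+\}$ has codimension at most $kn-n/2$. Let $\pi_Z$ be the orthogonal projection onto it. Sums over $b$ will run over an orthonormal basis of $Z$. We will show that
$$\mathcal M=\sum_b\|A_b\|_2^2$$
satisfies both $\mathcal M\gtrsim1$ and $\mathcal M\lesssim n^{-9/20}$, which is impossible.

*The estimate from below.* For $s\in\mathbb R^k$ put $q_s(x)=|\pi_Z(s\otimes x)|^2$. With $s^\nu=(e_\nu f_1,\dots,e_\nu f_k)$ we have
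$$\mathcal M=\int\sum_\nu q_{s^\nu}(x).$$
Call a unit vector $s$ *bad* if $\operatorname{tr}_\Pi q_s\le L_1$ for some $(d-2)$-plane $\Pi$. Let $\theta^2=1/(64k)$. We claim that there is a unit vector $s_0$ with $|\langle s,s_0\rangle|\le\theta$ for every bad $s$.

If not, choose bad vectors $s_1,\dots,s_k$ with the largest possible absolute determinant, and corresponding planes $\Pi_i$. Every bad vector has coefficients in $[-1,1]$ in this basis. Hence the dual basis vectors have length at most $1/\theta$, and the map
$$\iota:\bigoplus_i\Pi_i\to\mathbb R^k\otimes\mathbb R^{2n},\qquad(v_i)\mapsto\sum_is_i\otimes v_i,$$
has all its singular values at least $\theta/\sqrt k$. Its domain has dimension $k(n-3)$, so $\dim\iota^{-1}(Z)\ge n/2-3k\ge n/4$. Thus
$$\frac{n\theta^2}{4k}\le\|\pi_Z\iota\|_{HS}^2=\sum_i\operatorname{tr}_{\Pi_i}q_{s_i}\le kL_1=\frac{n\theta^2}{5k}.$$
This is absurd, and the claim follows.

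Let $S=\{s:\langle s,s_0\rangle=1,\ |s|\le1/(2\theta)\}$. Each $s\in S$ has $1\le|s|^2\le16k$, and $s/|s|$ is not bad. So for $0<\varepsilon\le1$, Lemma 5 provides an admissible function
$$h'\le2\min_{s\in S}\left(q_s+\varepsilon|x|^2\right).$$
Define another admissible function $h''$ by
$$\frac1{h''}=\Big(1-\frac1{2k}\Big)\frac1h+\frac1{2k}\,\frac1{h'} .$$
By the choice of $h$, the matrix of $N_{h''}^2$ in the basis $f_i$ has determinant at least $1/2$. Its eigenvalues are at most $(1-\frac1{2k})^{-1}$, so all of them are at least $1/4$.

Now let $s\in\mathbb R^k$ be arbitrary. If $|\langle s,s_0\rangle|\ge2\theta|s|>0$, then $s/\langle s,s_0\rangle\in S$ and we use $h''\le2kh'$. Otherwise we use $h''\le2h$. In both cases, on $\Sigma$,
$$h''\langle s,s_0\rangle^2\le4k\left(q_s(x)+\varepsilon d|s|^2\right)+8\theta^2h|s|^2 .$$
Take $s=s^\nu$, sum over $\nu$ and integrate:
$$\frac14\le4k\mathcal M+4k\varepsilon d\sum_i\|\nabla f_i\|_2^2+8\theta^2k .$$
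The last term equals $1/8$. Letting $\varepsilon\to0$, we conclude that
$$\mathcal M\ge\frac1{32k}. \tag{13}$$

*The estimate from above.* Let $Q(y)=\int(|\nabla y|^2-y^2)$, and let $\pi_>$ be the spectral projection for $(1+\delta,\infty)$. For $b\in Z$, the function $y_b$ has no spectrum in $(1,1+\delta]$. Hence
$$Q(y_b)\le\frac3\delta\left\|(1+\mathcal L)^{-1/2}\pi_>(\mathcal L-1)y_b\right\|_2^2 .$$
The sum of the right side over a basis of $Z$ is at most its sum over the standard basis of $\mathbb R^k\otimes\mathbb R^{2n}$. For the latter basis,
$$(\mathcal L-1)(x_\alpha f_i)=x_\alpha\mathcal Lf_i-2(\nabla f_i)_\alpha .$$

By Lemma 3.1, every $\mathbb R^{2n}$-valued $G\in H^1$ satisfies
$$\int\langle\nabla f_i,G\rangle\le N_h(f_i)\,\|G/\sqrt h\|_2\le CL^{-1/2}\|G\|_{H^1}.$$
By duality, $\sum_\alpha\|(1+\mathcal L)^{-1/2}(\nabla f_i)_\alpha\|_2^2\le C/L$.

If $\varphi\in F$ is an eigenfunction, its eigenvalue $\lambda$ is at most $\delta-\gamma$, and $(\mathcal L-1-\lambda)(x_\alpha\varphi)=-2(\nabla\varphi)_\alpha$. So $\sum_\alpha\|\pi_>(x_\alpha\varphi)\|_2^2\le4\gamma^{-2}\|\varphi\|_2^2$. The same holds for every $\varphi\in F$ with an extra factor $k$. We apply this to $\varphi=\mathcal Lf_i$, for which $\|\varphi\|_2^2\le C/L$ by Lemma 3.2. Altogether,
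$$\sum_bQ(y_b)\lesssim\delta^{-1}\gamma^{-2}L^{-1}\lesssim n^{-7/10}. \tag{14}$$

On the other hand, testing the equation of $\langle b_j,x\rangle$ with $f_jy_b$ and summing over $j$ yields the identity
$$Q(y_b)=\|A_b\|_2^2+\sum_{i,j}\Big\langle\int f_j\,x\wedge\nabla f_i\,,\ b_i\otimes b_j\Big\rangle .$$
By Lemma 4, the last sum equals
$$2\sum_j\int\langle b_j,\sigma(\nabla f_j,A_b)\rangle+\sum_{i,j}\langle\Psi(f_j,f_i),\,b_i\otimes b_j\rangle .$$
The first term has absolute value at most $2\sqrt k\,\|A_b\|_2/L$. Since $\dim Z\le2kn$, its sum over $b$ is $\lesssim\sqrt{\mathcal M/n}$ in absolute value.

For the second term, the matrix $\sum_bb_i\otimes b_j$ is a block of $\pi_Z$ and has operator norm at most one. So the sum over $b$ of that term is bounded in absolute value by $\sum_{i,j}\|\Psi(f_j,f_i)\|_*\lesssim n^{-9/20}$. With (14), this gives
$$\mathcal M\lesssim n^{-7/10}+\sqrt{\mathcal M/n}+n^{-9/20}.$$
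Hence $\mathcal M\lesssim n^{-9/20}$, which contradicts (13). ◇

### 4.4 Minimal Legendrian submanifolds and conical singularities

The proof of Theorem 1 is now complete, and we turn to cones with smooth links.

**Corollary 1** *There is an absolute constant $c>0$ with the following property. If $\psi:M^{n-1}\to\mathbb S^{2n-1}$, $n\ge3$, is a minimal Legendrian immersion of a closed connected manifold and is not totally geodesic, then*
$$\operatorname{Vol}(M)\ge c\,n^c\,\operatorname{Vol}(\mathbb S^{n-1}).$$

*Proof:* The Lagrangian angle of the cone over $\psi$ is constant modulo $\pi$. After a change of phase and a choice of orientation, the cone is special Lagrangian, with density $\Theta=\operatorname{Vol}(M)/\operatorname{Vol}(\mathbb S^{n-1})$.

Suppose that $n>C\Theta^C$, with $C$ as in Theorem 1. Then an irreducible summand of the cone splits off a line $\mathbb Re$. So $\langle\psi,Je\rangle$ vanishes on a set of positive measure, and by analyticity on all of $M$. Thus $e$ is tangent to the cone everywhere, and $u=\langle\psi,e\rangle$ is a nonzero solution of $\nabla^2u=-u\,g$, where $g$ is the induced metric. By Obata's theorem $M$ is a unit round sphere. The Gauss equation and minimality then show that $\psi$ is totally geodesic. ◇

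**Corollary 2** *A special Lagrangian cone in $\mathbb C^n$, $n\ge3$, that is smooth away from the origin and has density less than $c\,n^c$ is a sum of planes. Consequently, near an isolated conical singularity (in the sense of [15]) of density less than $c\,n^c$, a special Lagrangian $n$-fold in a Calabi–Yau manifold is a union of smooth sheets meeting transversally.*

*Proof:* For the first assertion, apply Corollary 1 to each connected component of the link. For the second, each end at the singular point then defines a calibrated current of density one there. It is smooth by Allard's theorem [2]. ◇

**Remark 3** In particular, for all large $n$, the least density of a special Lagrangian cone of $\mathbb C^n$ with an isolated singularity is exactly $2$, and only pairs of transverse planes attain it. For connected links and even $n$, the infimum of the densities lies between $c\,n^c$ and $\sqrt{\pi n}$. We do not know whether Example 1 attains it when $n$ is large.

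## References

[1] S. Aida and D. Stroock, Moment estimates derived from Poincaré and logarithmic Sobolev inequalities, *Math. Res. Lett.* 1 (1994), 75–86.

[2] W.K. Allard, On the first variation of a varifold, *Ann. of Math.* 95 (1972), 417–491.

[3] F.J. Almgren, Optimal isoperimetric inequalities, *Indiana Univ. Math. J.* 35 (1986), 451–547.

[4] D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[5] N. Bouleau and F. Hirsch, *Dirichlet Forms and Analysis on Wiener Space*, de Gruyter, 1991.

[6] G. Carron, Inégalités de Hardy sur les variétés riemanniennes non-compactes, *J. Math. Pures Appl.* 76 (1997), 883–891.

[7] I. Castro and F. Urbano, On a new construction of special Lagrangian immersions in complex Euclidean space, *Q. J. Math.* 55 (2004), 253–265.

[8] S.Y. Cheng, P. Li and S.T. Yau, Heat equations on minimal submanifolds and their applications, *Amer. J. Math.* 106 (1984), 1033–1065.

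[9] T.H. Colding and W.P. Minicozzi II, Complexity of parabolic systems, *Publ. Math. IHÉS* 132 (2020), 83–135.

[10] J. Ge and F. Li, Volume gap for minimal submanifolds in spheres, II, arXiv:2608.21144.

[11] E.M. Harrell and J. Stubbe, On trace identities and universal eigenvalue estimates for some partial differential operators, *Trans. Amer. Math. Soc.* 349 (1997), 1797–1809.

[12] J. Harris, *Algebraic Geometry: A First Course*, Springer, 1992.

[13] R. Harvey and H.B. Lawson, Calibrated geometries, *Acta Math.* 148 (1982), 47–157.

[14] M. Haskins, The geometric complexity of special Lagrangian $T^2$-cones, *Invent. Math.* 157 (2004), 11–70.

[15] D. Joyce, Singularities of special Lagrangian submanifolds, arXiv:math/0310460.

[16] OpenAI, The Solomon–Yau least-volume theorem, preprint, 2026, github.com/openai/math.

[17] P. Wang and Z. Xie, Area gaps for minimal surfaces in spheres, arXiv:2610.28317.
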